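\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\fpr}{fpr}
\newcommand{\F}{\mathbb F}
\numberwithin{equation}{section}
\title{Intersections of conjugates of arbitrary subgroups of finite groups}
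\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Vdovin conjectured that a soluble subgroup of a finite group with trivial soluble radical has five conjugates with trivial intersection, and this was recently proved by Yang, Yang and Zhong. We prove a theorem of this kind for arbitrary subgroups. Let $d(H)$ be the largest degree of an alternating or classical composition factor of $H$. If $H$ contains no nontrivial subnormal subgroup of the finite group $G$, then some $d(H)+c$ conjugates of $H$ intersect trivially, where $c$ is an absolute constant. The bound is optimal apart from the value of $c$. It extends the solution of Babai's base size conjecture beyond primitive groups, and it replaces the linear bounds of Liebeck--Shalev and Burness--Shalev by one with leading coefficient~$1$.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}

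Let $H$ be a core-free subgroup of a finite group $G$, and denote by $b(G,H)$ the least number of conjugates of $H$ with trivial intersection. This is the base size of $G$ on the cosets of $H$, and $|G|\le[G:H]^{b(G,H)}$.

Suppose first that $H$ is soluble and that $G$ has trivial soluble radical. Babai, Goodman and Pyber \cite{BGP} showed that $|G|$ is bounded by a fixed power of $[G:H]$, and Zheng \cite{Zheng} found the best exponent. Behind these results lies the conjecture that $b(G,H)$ itself is bounded, by $7$ according to Babai, Goodman and Pyber and by $5$ according to Vdovin \cite[Problem~17.41]{Kourovka}. Vdovin \cite{Vdovin} reduced the problem to almost simple groups, Burness \cite{BurnessSol} settled the primitive case, and Yang, Yang and Zhong \cite{YYZ} have now proved the bound $5$ in general.

For nonsoluble $H$, the corresponding problem has been studied for primitive groups. Following the order bound of Babai, Cameron and P\'alfy \cite{BCP}, Babai conjectured that a primitive group with no alternating or classical composition factor of degree greater than $d$ has a base of size bounded in terms of $d$. Gluck, Seress and Shalev \cite{GSS} proved this with a quadratic bound, and Liebeck and Shalev \cite{LS99} with a linear one. Burness and Shalev \cite{BurnessShalev} obtained a linear bound when the restriction is imposed only on the point stabiliser.

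We prove a bound that covers both situations and has the optimal dependence on $d$. For a nonabelian simple group $T$, put $\deg T=m$ if $m\ge9$ and $T$ is either $A_m$ or a classical group with natural module of dimension $m$. (Orthogonal groups of odd dimension are taken in odd characteristic.) Put $\deg T=0$ in all other cases. Let $d(H)$ be the largest degree of a nonabelian composition factor of $H$, with $d(H)=0$ if $H$ is soluble.

\begin{theoremA}
There is an absolute constant $c$ with the following property. If $G$ is a finite group and $H\le G$ contains no nontrivial subnormal subgroup of $G$, then
\[
b(G,H)\le d(H)+c.
\]
\end{theoremA}

Since $b(S_{d+1},S_d)=d$, only the constant $c$ can be improved. The hypothesis cannot be weakened to $H$ being core-free (Remark~\ref{rem:sharp}). It holds when $H$ is maximal and core-free, and also when $H$ is soluble and meets the Fitting subgroup of $G$ trivially. On passing to a quotient, we obtain a statement with no hypothesis on $H$.

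\begin{theoremB}
Let $H$ be any subgroup of a finite group $G$. Let $O$ be the largest normal subgroup of $G$ all of whose composition factors are isomorphic to composition factors of $H$. Then some $d(H)+c$ conjugates of $H$ have intersection contained in $O$. In particular, $[G:O]\le[G:H]^{d(H)+c}$.
\end{theoremB}

\begin{corollaryC}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $G$ be a finite transitive group with point stabiliser $H$, and suppose that every normal subgroup of $G$ is transitive or semiregular. Then $G$ has a base of size at most $d(H)+c$. This applies to all primitive and quasiprimitive groups.
\item Let $V$ be a finite vector space of characteristic $p$, and let $L\le\GL(V)$ satisfy $O_p(L)=1$. Then $L$ has a base of size at most $d(L)+c$ on $V$. This applies to all completely reducible groups.
\item Let $\pi$ be a set of primes and let $p\notin\pi$ be a prime. Every $\pi$-subgroup of a finite group $G$ has $p+c$ conjugates whose intersection lies in $O_\pi(G)$.
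\end{enumerate}
\end{corollaryC}

We do not compute $c$, so we do not recover the sharp value $5$ of \cite{YYZ}. Our proof is independent of that paper, but depends on the classification of finite simple groups.

The proof has a local and a global part. The local part (Theorem~\ref{thm:simple}) concerns arbitrary core-free subgroups of almost simple groups. It uses the probabilistic method of \cite{LS99}, the estimates of Halasi, Liebeck and Mar\'oti \cite{HLM} for primitive actions, and the character bound of Larsen and Tiep \cite{LT}. In the global part, permutations of direct factors are removed by colouring the factors with inequivalent tuples, as in \cite{Seress,Vdovin,DHM}.

The main difficulty is that $H$ need not act completely reducibly on the abelian chief factors of $G$, so conjugating by elements of the generalised Fitting subgroup is not enough. We also conjugate by elements lying over certain components of $G/F(G)$. To lose only an additive constant, each conjugate must serve several purposes at once. This is made possible by a particular completely reducible section of $F(G)$ (Lemma~\ref{lem:section}).

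In Section~\ref{sec:consequences} we deduce Theorem~B and Corollary~C and give examples. Section~\ref{sec:reduction} states the local theorem, and Sections~\ref{sec:fitting} and~\ref{sec:global} contain the global argument. Alternating and classical groups are treated in Sections~\ref{sec:alt} and~\ref{sec:classical}, and the proof of Theorem~A is assembled in Section~\ref{sec:completion}.

All groups are finite, actions are on the right, and logarithms are to base $2$. We write $F(G)$ for the Fitting subgroup, $E(G)$ for the product of the components and $G^{(\infty)}$ for the last term of the derived series. The degree of a quasisimple group is that of its simple quotient. Constants implied by $O(\cdot)$ are absolute.

\section{Consequences and sharpness}\label{sec:consequences}

\begin{proof}[Proof of Theorem~B, assuming Theorem~A]
Suppose that $HO/O$ contains a nontrivial subnormal subgroup of $G/O$. Then it contains a simple subnormal subgroup $S$ of $G/O$. As $S$ is subnormal in $HO/O$, it is isomorphic to a composition factor of $H$. All composition factors of the normal closure of $S$ in $G/O$ are isomorphic to $S$, which contradicts the choice of $O$. So Theorem~A applies to $HO/O\le G/O$, and $d(HO/O)\le d(H)$.
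\end{proof}

\begin{proof}[Proof of Corollary~C]
(i) Suppose that $1\ne S\le H$ is subnormal in $G$. Its normal closure $N$ in $G$ is not semiregular, so $G=HN$. The normal closure $S_1$ of $S$ in $H$ is a join of subnormal subgroups, so it is subnormal in $N$. Since $G=HN$, the normal closure of $S_1$ in $N$ is $N$. Hence $N=S_1\le H$, a contradiction. Now apply Theorem~A.

(ii) The group $G=V\rtimes L$ has $F(G)=V$ and $E(G)=1$. So every simple subnormal subgroup of $G$ lies in $V$, and Theorem~A applies to $L\le G$.

(iii) The order formulas show that a simple group of degree at least $p+1$ has order divisible by $p$. Thus a $\pi$-subgroup $H$ has $d(H)\le p$. Apply Theorem~B and note that $O\le O_\pi(G)$.
\end{proof}

\begin{remark}\label{rem:sharp}
For $d\ge9$ we have $d(S_d)=d=b(S_{d+1},S_d)$. The group $\GL_d(q)$ has base size $d$ on its natural module. For $p\ge5$, the $p'$-subgroup $S_{p-1}$ of $S_p$ needs $p-1$ conjugates. So the numbers of conjugates and the base sizes in Section~\ref{sec:intro} are all optimal up to the value of $c$.

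The groups $C_2\wr C_n$ on $2n$ points and $A_5\wr C_n$ on $5n$ points have base sizes $n$ and $3n$, although their point stabilisers have $d(H)=0$. Thus Theorem~A fails for core-free subgroups, even when the soluble radical is trivial.
\end{remark}

\section{Reduction to finite simple groups}\label{sec:reduction}

Call a group \emph{$d$-bounded} if all its nonabelian simple sections have degree at most $d$. This property passes to subgroups and quotients.

\begin{lemma}\label{lem:sections}
There is an absolute constant $c_0$ such that every group $H$ is $(d(H)+c_0)$-bounded.
\end{lemma}

\begin{proof}
A nonabelian simple section $S$ of $H$ is a section of a composition factor $T$ of $H$. The group $T$ embeds in $\PGL_n(K)$ for some field $K$ and some $n\le\deg T+O(1)$. By the theorem of Feit and Tits \cite{FT}, a nonabelian simple section of a finite subgroup of $\PGL_n(K)$ has a nontrivial projective representation of dimension at most $n$ over some field. Every such representation of $S$ has dimension at least $\deg S-2$; see \cite[Sections~5.3 and~5.4]{KL}.
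\end{proof}

\begin{lemma}\label{lem:colour}
Let $d\ge9$, let $r=\lceil\log 48d\rceil$, and let $X$ be $d$-bounded.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $X\le\Sym(\Omega)$, then $|X|\le d^{|\Omega|}$, and some map $\kappa:\Omega\to\{0,1\}^r$ is preserved by no nonidentity element of $X$.
\item Let $X$ act on a disjoint union of finite sets $\Theta_i$ $(i\in I)$, permuting these sets. Suppose that the stabiliser of each $\Theta_i$ has at least $2^r$ orbits on $\Theta_i$. Then there are $\tau_i\in\Theta_i$ such that any element of $X$ preserving $\{\tau_i:i\in I\}$ fixes every $\tau_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The order bound follows from \cite[Corollary~1.5]{Maroti}. By \cite[Theorem~1.2]{DHM}, a transitive group $Y$ of degree $k>1$ has a colouring with at most $48|Y|^{1/k}$ colours that only the identity preserves. Apply this to each orbit of $X$.

(b) Choose $\kappa$ as in (a) for the group induced on $I$. Let $I_0$ be an orbit of $X$ on $I$. Then $X$ has at least $2^r$ orbits on $\bigcup_{i\in I_0}\Theta_i$, and each meets every $\Theta_i$ with $i\in I_0$. Label $2^r$ of these orbits by the elements of $\{0,1\}^r$, and take $\tau_i\in\Theta_i$ in the orbit labelled $\kappa(i)$. An element preserving $\{\tau_i:i\in I\}$ preserves $\kappa$. It therefore fixes every $i$, and hence every $\tau_i$.
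\end{proof}

We shall produce the orbits needed in (b) by \emph{appending points}. If a tuple of points of a set $\Delta$ has trivial stabiliser, then its $|\Delta|^k$ extensions by $k$ further points have trivial stabiliser and lie in distinct orbits.

We identify a nonabelian simple group $T$ with its group of inner automorphisms. If $B\le\Aut(T)$ and $T\not\le B$, then $B$ is core-free in $TB$, and its conjugates in $TB$ are conjugates under $T$. The following is the local theorem.

\begin{theorem}\label{thm:simple}
There are positive integers $c_1$ and $d_0$ such that the following hold for every nonabelian simple group $T$ and every $B\le\Aut(T)$ with $T\not\le B$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $b(TB,B)\le\deg T+c_1$.
\item If $d\ge d_0$, the group $B$ is $d$-bounded and $\deg T\ge d+c_1$, then $b(TB,B)\le d/2$.
\end{enumerate}
In particular, $b(TB,B)\le d+2c_1$ whenever $B$ is $d$-bounded and $d\ge d_0$.
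\end{theorem}

Its proof occupies Sections~\ref{sec:alt}--\ref{sec:completion} and uses the following known results. A maximal subgroup of a classical simple group of degree $m$ is a \emph{subspace subgroup} if it is $\mathrm O_m^\pm(q)<\Sp_m(q)$ with $q$ even, or if it is the stabiliser of a proper nonzero subspace of the natural module. Outside the linear case, this subspace is totally singular, nondegenerate, or a nonsingular $1$-space of an orthogonal space in characteristic $2$. By passing to the perpendicular space or to the dual module, we always assume that its dimension is at most $m/2$.

\begin{theorem}\label{thm:known}
Let $X$ be almost simple with socle $T$, and let $M$ be a core-free maximal subgroup of $X$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $b(X,M)\le2\log|X|/\log[X:M]+24$ \cite[Theorem~1.1]{HLM}.
\item If $T=A_m$ with $m\ge9$ and $M$ is primitive on the $m$ points, then $b(X,M)\le5$ \cite{BGS}.
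\item If $X=T$ is classical of degree $m\ge9$ and $M$ is not a subspace subgroup, then $b(T,M)\le5$ \cite[Theorem~1.1]{BurnessCl}.
\item If $X=T$ is classical of degree $m\ge9$ and $M$ is the stabiliser of a subspace of dimension $k\le m/2$, then $b(T,M)\le m/k+11$ \cite[Theorem~3.3]{HLM}.
\end{enumerate}
\end{theorem}

\section{The Fitting subgroup and primitive linear groups}\label{sec:fitting}

\begin{lemma}\label{lem:section}
Let $G$ be a group, and write $F=F(G)$, $E=E(G)$ and $W=F/\Phi(F)$. There are a $G$-submodule $W_0$ of $W$, irreducible $G$-modules $V_1,\ldots,V_s$ and a surjective $G$-homomorphism
\[
\theta=(\theta_1,\ldots,\theta_s):W_0\longrightarrow V=V_1\oplus\cdots\oplus V_s
\]
with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $C_G(V)\cap C_G(E)=F$.
\item If $\bar N\trianglelefteq G/F$ is a product of components of $G/F$ and centralises $V_i$, then $\theta_i$ vanishes on $W_0\cap[W,\bar N]$.
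\end{enumerate}
\end{lemma}

\begin{proof}
Fix a prime $p$ dividing $|W|$, and let $W_p$ be the Sylow $p$-subgroup of $W$. Let $\mathcal M_p$ consist of the abelian minimal normal $p'$-subgroups of $G/F$ and the normal closures of the components of $G/F$. Distinct members of $\mathcal M_p$ commute, and each is a $p'$-group or perfect. Hence
\[
[X,M,M']=[X,M',M]\qquad\text{and}\qquad[X,M,M]=[X,M]
\]
for every $\F_p[G/F]$-module $X$ and all $M,M'\in\mathcal M_p$. For $\Sigma\subseteq\mathcal M_p$, let $[X,\Sigma]$ be the iterated commutator of $X$ with all members of $\Sigma$, with $[X,\varnothing]=X$. This is a submodule, and $[[X,\Sigma],\Sigma']=[X,\Sigma\cup\Sigma']$.

Let $\Sigma_1,\ldots,\Sigma_t$ be the maximal subsets $\Sigma$ with $[W_p,\Sigma]\ne0$. Put $X_i=[W_p,\Sigma_i]$ and $X=\sum_iX_i$. Then $[X_i,\Sigma_i]=X_i$, while $[X_j,\Sigma_i]=0$ for $j\ne i$ by maximality. So $\sum_{j\ne i}X_j$ is a proper submodule of $X$. Choose an irreducible quotient $\theta_i:X\to V_i$ that vanishes on this submodule. Then $\theta_i(X_i)=V_i$, so $[V_i,\Sigma_i]=V_i$ and $X$ maps onto $V_1\oplus\cdots\oplus V_t$. Taking the direct sum over all $p$ defines $W_0$ and $\theta$.

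(a) The group $C=C_G(V)\cap C_G(E)$ is normal in $G$ and contains $F$. Suppose that $C\ne F$, and let $M=K/F\le C/F$ be a minimal normal subgroup of $G/F$. If $M\in\mathcal M_p$, then $M$ lies in no $\Sigma_i$, because it centralises $V_i$. Hence $[W_p,M]=0$, and $K$ induces a $p$-group of automorphisms on $O_p(G)$.

If $M$ is nonabelian, this holds for every $p$. Then $K^{(\infty)}$ centralises $FE$, so it lies in $F$, a contradiction. If $M$ is an abelian $p_0$-group, it holds for every $p\ne p_0$. Then a Sylow $p_0$-subgroup of $K$ centralises $O_{p_0'}(F)$, so $K$ is nilpotent. This is again a contradiction.

(b) Let $V_i$ have characteristic $p$. The group $\bar N$ is a product of members $M$ of $\mathcal M_p$, none of which lies in $\Sigma_i$. By maximality, $[[W_p,M],\Sigma_i]=0$ for each of them. So $[[W_p,\bar N],\Sigma_i]=0$. The image $Y$ of $W_0\cap[W,\bar N]$ in $V_i$ is therefore a submodule with $[Y,\Sigma_i]=0$. Since $V_i$ is irreducible and $[V_i,\Sigma_i]=V_i$, we have $Y=0$.
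\end{proof}

We use the structure theorem for primitive linear groups of large base size. All tensor factors except the largest are collected into one, as in \cite[Section~3]{DHM}.

\begin{theorem}[Liebeck--Shalev {\cite{LS02}, \cite[Theorem~1 and Proposition~2]{LS14}}]\label{thm:LS}
There is an absolute constant $c_2$ with the following property. Let $L$ be an irreducible primitive linear group on a finite $\F_p$-space $U$, with base size greater than $c_2$. Then $U$ has the structure of an $\F_q$-space on which $L$ acts semilinearly, and there are a decomposition
\[
U=U_1\otimes_{\F_q}U_2,\qquad\dim U_1\le\dim U_2=m,
\]
and a quasisimple normal subgroup $S$ of $L$ contained in $1\otimes\GL(U_2)$. Either $S$ is alternating and $U_2$ is its fully deleted permutation module, or $S$ is classical and $U_2$ is its natural module with scalars extended to $\F_q$.
\end{theorem}

In this situation, $S$ is absolutely irreducible on $U_2$, and $m\le\deg S$ if $m\ge9$. The ring
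\[
A=1\otimes\End_{\F_q}(U_2)
\]
is generated by $S$ and $\F_q$, so it is normalised by $L$. Part (a) of the next lemma is a variant of the tensor product arguments in \cite{LS02}.

\begin{lemma}\label{lem:three}
With this notation, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There are $u_1,u_2,u_3\in U$, with $u_1\ne0$, whose common stabiliser in $L$ lies in $A$.
\item There are linearly independent $w_1,\ldots,w_m\in U$ whose common stabiliser in $L\cap A$ is trivial.
\item If $X\trianglelefteq L$ and $X\subseteq A$, then either $X$ consists of $\F_q$-scalars or $X^{(\infty)}=S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a_1,\ldots,a_k$ and $b_1,\ldots,b_m$ be bases of $U_1$ and $U_2$.

(a) The rings $A$ and $A'=\End_{\F_q}(U_1)\otimes1$ are the centralisers of each other in $\End_{\F_p}(U)$. In particular, $L$ normalises $A'$. The ring $A'$ has two generators $\alpha,\beta$: identify $U_1$ with $\F_{q^k}$, and take multiplication by a primitive element and the $q$-th power map. Put
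\[
u_1=\sum_{i=1}^ka_i\otimes b_i,\qquad u_2=u_1\alpha,\qquad u_3=u_1\beta.
\]
An element of $A'$ is determined by its value on $u_1$. If $g\in L$ fixes the three vectors, then $u_1g^{-1}\alpha g=u_1\alpha$, so $g$ commutes with $\alpha$. Similarly $g$ commutes with $\beta$. Hence $g\in A$.

(b) Take $w_i=a_1\otimes b_i$.

(c) The centraliser of $S$ in $A$ is $\F_q$. If $S\le X$, then $X/S$ is soluble, since $\Out(S)$ is soluble. Otherwise $[X,S]\le X\cap S\le Z(S)$, so $X$ centralises $S$.
\end{proof}

\section{The local-to-global argument}\label{sec:global}

\begin{theorem}\label{thm:global}
Assume Theorem~\ref{thm:simple}, and let $d$ be a sufficiently large integer. If $H\le G$ is $d$-bounded and contains no nontrivial subnormal subgroup of $G$, then $b(G,H)\le d+2c_1+5$.
\end{theorem}

\begin{proof}
Write $F=F(G)$ and $E=E(G)$. By hypothesis, $H\cap F=1$ and $H$ contains no component of $G$. Put
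\[
n=d+2c_1+4,\qquad\ell=\lfloor d/2\rfloor,\qquad D=d+c_1,\qquad r=\lceil\log48d\rceil.
\]
We assume that $d\ge\max\{d_0,384\}$, $r+3\ge c_2$ and $\ell\ge4r+3$.

We shall choose elements $z_j=e_jg_jf_j$ for $1\le j\le n$ such that
\begin{equation}\label{eq:shape}
e_j\in E,\qquad g_j\in C_G(E),\qquad f_j\in F,\qquad g_1=\cdots=g_\ell=1.
\end{equation}
Let $x\in H\cap H^{z_1}\cap\cdots\cap H^{z_n}$, so that
\[
h_j=z_jxz_j^{-1}x^{-1}\in H\qquad(1\le j\le n).
\]
We must show that $x=1$. The $e_j$ are chosen in Steps~1 and~2, the $f_j$ in Step~3 and the $g_j$ in Step~4. No choice depends on $x$, and the conclusion of each step holds for all later choices satisfying \eqref{eq:shape}.

Write $\tilde E=EF/F=T_1\times\cdots\times T_k$ with each $T_i$ simple, and let $\tilde e_j$ be the image of $e_j$. The kernel of the action of $G$ on $\tilde E\cong E/Z(E)$ is $C_G(E)$. Let $B_i\le\Aut(T_i)$ be the group induced by $N_H(T_i)$. Say that $T_i$ has \emph{type I} if $T_i\not\le B_i$, and \emph{type II} otherwise. The action of $H$ preserves types. By \eqref{eq:shape}, the element $h_j$ induces on $\tilde E$ the inner automorphism given by
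\begin{equation}\label{eq:inner}
\tilde e_j\cdot(x\tilde e_jx^{-1})^{-1}.
\end{equation}

\medskip
\noindent\emph{Step 1. Factors of type I.}

For $T_i$ of type I, let $\Delta_i$ be the set of right cosets of $B_i\cap T_i$ in $T_i$. Then $H$ acts by conjugation on the disjoint union of these sets. The action of $B_i$ on $\Delta_i$ is equivalent to its action on the cosets of $B_i$ in $T_iB_i$. Let $\Theta_i$ be the set of $n$-tuples in $\Delta_i$ with trivial stabiliser in $B_i$.

The group $B_i$ has at least $2^r$ orbits on $\Theta_i$. Indeed, if $\deg T_i\ge d/2$, then $|\Delta_i|^2\ge d^2/4\ge2^r$, and we append two points to a base of size at most $d+2c_1$. Otherwise we append $r$ points to a base of size at most $d/2+c_1$. Both bases exist by Theorem~\ref{thm:simple}, and the resulting tuples have length at most $n$.

Choose $\tau_i\in\Theta_i$ by Lemma~\ref{lem:colour}(b), and let the $T_i$-coordinate of $\tilde e_j$ represent the $j$-th entry of $\tau_i$. Since $h_j\in H$, the $T_i$-coordinate of \eqref{eq:inner} lies in $B_i\cap T_i$. So $x\tilde e_jx^{-1}$ and $\tilde e_j$ determine the same point of each $\Delta_i$. This says that $x$ preserves the set of tuples $\tau_i$. Hence $x$ fixes every $\tau_i$, and so centralises every factor of type I.

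\medskip
\noindent\emph{Step 2. Factors of type II.}

Let $\tilde E_2$ be the product of the factors of type II, and put
\[
J=\tilde E_2\cap(H\cap EF)F/F.
\]
This subgroup is $H$-invariant. It contains no $T_i$. For if $T_i=KF/F\le J$, with $K$ a component of $G$, then $(H\cap KF)^{(\infty)}$ lies in $K$ and covers $T_i$, so $K\le H$.

The projection of $J$ to a factor $T_i$ of type II is normalised by $B_i\ge T_i$, so it is $1$ or $T_i$. A subdirect product of nonabelian simple groups is a direct product of full diagonal subgroups. We can therefore write
\[
\tilde E_2=\prod_IT_I,\qquad J=\prod_IJ_I,\qquad T_I=\prod_{i\in I}T_i,
\]
where $I$ runs over an $H$-invariant partition of the indices of type II. For each $I$, either $|I|=1$ and $J_I=1$, or $|I|\ge2$ and $J_I$ is a full diagonal subgroup of $T_I$. Let $\Delta_I$ be the set of right cosets of $J_I$ in $T_I$, and let $B_I\le\Aut(T_I)$ be induced by $N_H(T_I)$.

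We claim that some $3(r+1)$ points of $\Delta_I$ have trivial stabiliser in $B_I$. Let $T$ be a simple factor of $T_I$, and choose generators $a,a'$ of $T$. If $|I|=1$, these two points suffice. If $|I|\ge2$, identify $T_I$ with $T^I$ so that $J_I$ consists of the constant functions. Then $B_I\le\Aut(T)\times\Sym(I)$. For a proper nonempty subset $Y$ of $I$ and $1\ne t\in T$, let $\omega(Y,t)$ be the coset of the function equal to $t$ on $Y$ and to $1$ elsewhere. If $(\alpha,\sigma)$ fixes $\omega(Y,t)$, then either
\[
Y^\sigma=Y\ \text{ and }\ t^\alpha=t,\qquad\text{or}\qquad Y^\sigma=I\setminus Y\ \text{ and }\ t^\alpha=t^{-1}.
\]
As $a$ and $a'$ do not commute, no automorphism inverts all of $a$, $a'$ and $aa'$. So an element fixing $\omega(Y,a)$, $\omega(Y,a')$ and $\omega(Y,aa')$ satisfies $Y^\sigma=Y$ and $\alpha=1$. By Lemma~\ref{lem:colour}(a), there are at most $r$ proper nonempty subsets of $I$ with trivial common stabiliser in the group induced by $B_I$. Using these sets and one singleton as $Y$ proves the claim.

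Appending $r$ points shows that $B_I$ has at least $2^r$ orbits on the $\ell$-tuples in $\Delta_I$ with trivial stabiliser. Choose such tuples $\tau_I$ by Lemma~\ref{lem:colour}(b). For $j\le\ell$, let the $T_I$-coordinate of $\tilde e_j$ represent the $j$-th entry of $\tau_I$. For $j>\ell$, let it be trivial. Lift each $\tilde e_j$ to $e_j\in E$.

Let $j\le\ell$. Then $z_j\in EF$, so $h_j\in H\cap EF$, and the image of $h_j$ in $\tilde E$ is \eqref{eq:inner}. By Step~1, its coordinates of type I are trivial. Thus it lies in $J$. As in Step~1, it follows that $x$ fixes every $\tau_I$. Hence
\begin{equation}\label{eq:centE}
x\in C_G(E).
\end{equation}

\medskip
\noindent\emph{Step 3. Choosing the elements $f_j$.}

Take $W_0$, $\theta$ and $V=\bigoplus_iV_i$ from Lemma~\ref{lem:section}. In each $V_i$, choose a system of imprimitivity for $G$ whose blocks have the least possible dimension; the system $\{V_i\}$ is allowed. Let $\mathcal U$ be the set of all the blocks. Then $V=\bigoplus_{U\in\mathcal U}U$, and $N_G(U)$ induces an irreducible primitive group $L_U$ on each $U$.

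Call $U$ \emph{small} if $L_U$ has a base of size at most $r+3$, and \emph{large} otherwise. For large $U$, let $S_U$, $A_U$ and $m_U$ be the group, ring and dimension from Section~\ref{sec:fitting}. We choose them for one block in each $V_i$ and transport them to the others by $G$. This is well defined, since $L_U$ normalises $S_U$ and $A_U$. By Lemma~\ref{lem:three}, $L_U$ has a base of size at most $m_U+3$. Hence
\[
r<m_U\le\deg S_U.
\]

For small $U$, let $\Theta_U$ be the set of $\ell$-tuples in $U$ with trivial stabiliser in $L_U$. For large $U$, let $\Theta_U$ be the set of $\ell$-tuples in $U$ such that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item the first entry is nonzero, and the stabiliser of the tuple in $L_U$ lies in $A_U$;
\item if $\deg S_U\le D$, then the tuple extends to an $n$-tuple with trivial stabiliser in $L_U$.
\end{enumerate}
The sets $\Theta_U$ are permuted by $G$, and $L_U$ has at least $2^r$ orbits on $\Theta_U$. For small $U$, this follows by appending $r$ points. For large $U$ and $\varepsilon\in\{0,1\}^r$, use the vectors of Lemma~\ref{lem:three} to form the sequence
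\[
u_1,\ u_2,\ u_3,\ \sum_{i=1}^r\varepsilon_iw_i,\ w_1,\ \ldots,\ w_{m_U},\ 0,\ 0,\ \ldots.
\]
Its first $\ell$ terms satisfy (1), and they satisfy (2) because $D+4\le n$. They include $w_1,\ldots,w_r$, so distinct $\varepsilon$ give distinct orbits.

Choose $\tau_U\in\Theta_U$ by applying Lemma~\ref{lem:colour}(b) to $H$. Extend each $\tau_U$ to an $n$-tuple, doing so as in (2) when $U$ is large and $\deg S_U\le D$. Let $v_j\in V$ be the sum of the $j$-th entries of these $n$-tuples. Choose $f_j\in F$ whose image $\bar f_j$ in $W=F/\Phi(F)$ lies in $W_0$ and satisfies $\theta(\bar f_j)=v_j$.

Let $R$ be the group of all elements of $C_G(E)$ that stabilise every $U\in\mathcal U$, act trivially on each small $U$, and induce an element of $A_U$ on each large $U$. Then $F\le R\trianglelefteq G$. For $j\le\ell$, \eqref{eq:shape} and \eqref{eq:centE} give
\[
h_j=f_jxf_j^{-1}x^{-1}\in H\cap F=1.
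\]
So $x$ fixes $v_1,\ldots,v_\ell$. It therefore preserves the set of tuples $\tau_U$, and so fixes each of them. Hence $x\in R$, and $x$ fixes a nonzero vector in each large block.

\medskip
\noindent\emph{Step 4. Choosing the elements $g_j$.}

By Lemma~\ref{lem:section}(a), $R/F$ acts faithfully on $V$. Put $\bar P=(R/F)^{(\infty)}$. By Lemma~\ref{lem:three}(c), for each large $U$, either $R$ acts on $U$ by scalars or $\bar P$ induces $S_U$ on $U$. Thus $\bar P$ is a perfect subdirect product of some of the groups $S_U$. Modulo a central subgroup, it is a subdirect product of nonabelian simple groups. Hence $\bar P$ is a central product of quasisimple groups, which are components of $G/F$.

If $\bar P$ induces $S_U$ on $U$, then exactly one component of $\bar P$ acts nontrivially on $U$, and it induces $S_U$. Every component of $\bar P$ arises in this way. Since $R$ stabilises each $U$, it normalises every component of $\bar P$.

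Let $\bar N$ be the product of the components of $\bar P$ of degree greater than $D$. Let $N$ be the last term of the derived series of the preimage of $\bar N$ in $G$. Then $N$ is perfect, $N\trianglelefteq G$, $N\le R$ and $NF/F=\bar N$.

Let $K$ be a component of $\bar N$, and let $B_K$ be the group induced by $H\cap R$ on $T_K=K/Z(K)$. It is $d$-bounded, so it does not contain $T_K$. By Theorem~\ref{thm:simple}(ii), there are $t_{K,j}\in T_K$ for $\ell<j\le2\ell$ such that
\[
\bigcap_{j=\ell+1}^{2\ell}B_K^{t_{K,j}}=1.
\]
For these $j$, choose $g_j\in N$ inducing $t_{K,j}$ on every $T_K$. Put $g_j=1$ for all other $j$. Then \eqref{eq:shape} holds.

Since $x\in R\trianglelefteq G$, we have $x\in(H\cap R)^{z_j}$ for every $j$. Both $E$ and $F$ centralise $R/F$, so $z_j$ acts on $T_K$ as $g_j$ does. Hence $x$ centralises every $T_K$, and therefore
\begin{equation}\label{eq:centN}
[N,x]\le F.
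\end{equation}

\medskip
\noindent\emph{Step 5. The action of $x$ on the large blocks.}

We first show that the conjugates with $g_j\ne1$ still force $x$ to fix the relevant parts of $v_j$. Let $1\le j\le n$. By \eqref{eq:centE} and \eqref{eq:centN}, we have $h_j\in H\cap F=1$. So $x$ commutes with $z_j$, and hence with $g_jf_j$.

Put $Y=[F,N]\Phi(F)$, a normal subgroup of $G$. By \eqref{eq:centN}, $[N,\langle x\rangle,N]\le Y$. Since $N$ is perfect, the three subgroups lemma gives $[N,x]\le Y$. Thus $x$ commutes modulo $Y$ with $g_j$, and so also with $f_j$. In additive notation,
\[
\bar f_j^{\,x}-\bar f_j\in W_0\cap[W,\bar N].
\]
By Lemma~\ref{lem:section}(b), it follows that
\begin{equation}\label{eq:allvectors}
\text{if $\bar N$ centralises $V_i$, then $x$ fixes the $V_i$-components of $v_1,\ldots,v_n$.}
\end{equation}

Now let $U\le V_i$ be a large block. If $R$ acts on $U$ by scalars, then $x$ acts trivially on $U$, since it fixes a nonzero vector. So suppose that $\bar P$ induces $S_U$.

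If $\deg S_U>D$, then $\bar N$ induces $S_U$. By \eqref{eq:centN}, $x$ induces an element of $A_U$ that centralises $S_U$. This is a scalar, so again $x$ acts trivially on $U$.

If $\deg S_U\le D$, then $\bar N$ centralises $U$. As $\bar N$ is normal, it centralises $V_i$. By \eqref{eq:allvectors}, $x$ fixes the whole $n$-tuple chosen in $U$, and this tuple has trivial stabiliser in $L_U$.

Thus $x$ centralises every large block, and it centralises the small blocks because $x\in R$. By \eqref{eq:centE} and Lemma~\ref{lem:section}(a), we obtain $x\in H\cap F=1$. Therefore $b(G,H)\le n+1$.
\end{proof}

\section{Alternating groups}\label{sec:alt}

We turn to Theorem~\ref{thm:simple}, beginning with subgroups of $T$ itself. The bounds on indices of subgroups of $A_m$ and $S_m$ used below follow from \cite[Section~5.2]{DM}.

\begin{proposition}\label{prop:alt}
Let $T=A_m$ with $m\ge9$, and let $B<T$. Then $b(T,B)\le m+24$. If $B$ is $d$-bounded, $d\ge164$ and $m\ge d+2$, then
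\[
b(T,B)=O\Bigl(\sqrt d\,\log d+\frac d{m-d}\Bigr).
\]
\end{proposition}

\begin{proof}
Let $M$ be a maximal subgroup of $T$ containing $B$. If $M$ is a point stabiliser, then $b(T,M)=m-2$. Otherwise $[T:M]\ge\binom m2$. Since $(m!)^2\le((m+1)/2)^{2m}\le\binom m2^m$, Theorem~\ref{thm:known}(a) gives the first assertion. For the second, we distinguish two cases.

\smallskip
\noindent\emph{Case 1: $m<d^{10}$.}
Let $\Gamma$ be a largest orbit of $B$. Suppose first that $|\Gamma|>\max\{d,m/2\}$. The induced group $B^\Gamma$ does not contain $\Alt(\Gamma)$. So it lies in a transitive core-free maximal subgroup of $B^\Gamma\Alt(\Gamma)$, which has index at least $2^{|\Gamma|/2}$. By Theorem~\ref{thm:known}(a), some $O(\log m)$ conjugates of $B$ under $\Alt(\Gamma)$ intersect in a subgroup $B_1$ fixing $\Gamma$ pointwise. An even permutation maps the complement of $\Gamma$ into $\Gamma$, so $B_1$ meets one of its conjugates trivially. Hence $b(T,B)=O(\log d)$.

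Otherwise $B$ stabilises a set of size $k$ with $\min\{m/4,m-d\}\le k\le m/2$. Indeed, we take the complement of $\Gamma$ if $|\Gamma|>m/2$, and a suitable union of orbits if $|\Gamma|\le m/2$. Put $t=m/k$, so that $2\le t\le4+d/(m-d)$. Now $B$ lies in a maximal subgroup of index at least $\frac12\binom mk\ge t^{k/2}$. Theorem~\ref{thm:known}(a) gives
\[
b(T,B)\le\frac{4t\log m}{\log t}+24\le\frac{40t\log d}{\log t}+24.
\]
This is $O(\sqrt d\log d)$ if $t\le\sqrt d$, and at most $80t+24$ otherwise.

\smallskip
\noindent\emph{Case 2: $m\ge d^{10}$.}
We show that $b(T,B)\le40$. In each nontrivial orbit of $B$, choose a system of blocks that are minimal subject to having size at least two. The stabiliser of such a block $\Lambda$ induces a primitive group $P_\Lambda$ on it. If $|\Lambda|>d$, then $P_\Lambda$ does not contain $\Alt(\Lambda)$. By Theorem~\ref{thm:known}(b), five conjugates of $P_\Lambda$ under $\Alt(\Lambda)$ then intersect trivially. Conjugating in all these blocks at once, we obtain five conjugates of $B$. Their intersection $B_1$ permutes the blocks, and an element of $B_1$ stabilising a block of size greater than $d$ fixes it pointwise.

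Split each block of size greater than $d$ into \emph{cells} of size two or three. Regard the other blocks and the fixed points of $B$ as cells too. Every cell has size at most $d$, and the support of an element of $B_1$ never meets a cell in exactly one point.

An element of $B_1$ with support of size $s$ is thus supported on at most $s/2$ cells. There are at most $(2em/s)^{s/2}$ choices for these cells, and then at most $(ed/2)^s$ choices for the support. By Lemma~\ref{lem:colour}(a), at most $d^s$ elements have a given support. So $B_1$ has at most $(11d^4m/s)^{s/2}$ elements with support of size $s$.

Let $x\in T$ have prime order $p$ and support of size $s$. Then
\[
|x^T|\ge\frac12\cdot\frac{m!}{(m-s)!\,p^{s/p}(s/p)!}\ge\frac12(m/e)^ss^{-s/2}.
\]
The probability that a random conjugate of $B_1$ contains $x$ is therefore
\[
\frac{|x^T\cap B_1|}{|x^T|}\le2\Bigl(\frac{11e^2d^4}m\Bigr)^{s/2}\le\Bigl(\frac{d^5}m\Bigr)^{s/2}\le m^{-s/4}.
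\]
At most $m^s$ permutations have support of size $s$. So eight independent random conjugates of $B_1$ intersect nontrivially with probability at most $\sum_{s\ge2}m^{-s}<1$.
\end{proof}

\section{Classical groups}\label{sec:classical}

Throughout this section, $T$ is a classical simple group of degree $m\ge9$ with field parameter $q$. By a theorem of Liebeck and Saxl \cite{LSaxl}, in any faithful primitive action of an almost simple group with socle $T$, a nonidentity element fixes a proportion at most $4/(3q)$ of the points. Suppose that $B\le\Aut(T)$ and $T\not\le B$. Every maximal subgroup of $TB$ containing $B$ is core-free. So the fixed point ratios of $TB$ on the cosets of $B$ satisfy
\begin{equation}\label{eq:fpr}
\fpr(x)\le\frac4{3q}\le\min\{2/3,q^{-1/2}\}\qquad(1\ne x\in TB).
\end{equation}

\begin{lemma}\label{lem:dim}
If $B<T$, then $b(T,B)\le m+11$.
\end{lemma}

\begin{proof}
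We may assume that $B$ is maximal. By Theorem~\ref{thm:known}(c),(d), we need only consider $T=\Sp_m(q)$ with $q$ even and $B$ the stabiliser of a quadratic form $Q$. Each quadratic form with the same polarisation is $Q_v(w)=Q(w)+(w,v)^2$ for a unique vector $v$. The vectors $v$ for which $Q_v$ lies in the $T$-orbit of $Q$ form a $B$-invariant set containing a nonzero vector. Since $B$ is irreducible, this set contains a basis $v_1,\ldots,v_m$. Then $Q,Q_{v_1},\ldots,Q_{v_m}$ is a base.
\end{proof}

\begin{lemma}\label{lem:char}
If $B<T$, then $b(T,B)=O(\log|T|/\log[T:B])$.
\end{lemma}

\begin{proof}
Let $1\ne x\in T$ and put $\lambda=\log|x^T|/\log|T|$. By \cite[Theorem~A]{LT}, there is an absolute constant $0<\gamma\le1$ such that
\[
|\chi(x)|\le\chi(1)^{1-\gamma\lambda}
\]
for every irreducible character $\chi$ of $T$.

Let $\mu$ be the least degree of a nontrivial irreducible character of $T$, and let $\rho$ be the untwisted Lie rank. The Landazuri--Seitz bounds \cite[Theorem~5.3.9]{KL} give $\mu\ge q^{\rho/2}$. By \cite[Theorem~1]{LP}, $T$ has at most $(6q)^\rho\le\mu^8$ conjugacy classes. So for every real $y\ge1$, at most $y^8$ irreducible characters have degree at most $y$.

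Write $h=[T:B]$. Each $\chi$ occurs in $1_B^T$ with multiplicity at most $\chi(1)$. Hence the constituents of degree at most $h^{1/20}$ contribute at most $h^{1/2}$ in absolute value to $1_B^T(x)$. The other constituents contribute at most $h\cdot h^{-\gamma\lambda/20}$. Putting $w=h^{-\gamma\lambda/20}$, we obtain
\[
\fpr(x)\le h^{-1/2}+w\le2w.
\]
If $w\le1/4$, then $2w\le w^{1/4}$. If $w>1/4$, then $\fpr(x)\le2/3<w^{1/4}$ by \eqref{eq:fpr}. In both cases,
\[
\fpr(x)\le w^{1/4}=|x^T|^{-\eta},\qquad\text{where }\eta=\frac{\gamma\log h}{80\log|T|}.
\]
Every nonidentity class $C$ has size greater than $\mu$. So the probability that $\lceil10/\eta\rceil$ independent random cosets have a nontrivial common stabiliser is at most $\sum_{C\ne\{1\}}|C|^{-9}\le\mu^{-1}<1$.
\end{proof}

\begin{lemma}\label{lem:index}
If $B\le T$ is $d$-bounded and $m>d\ge40$, then
\[
\log[T:B]\ge\frac{m-d}{192m}\log|T|.
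\]
\end{lemma}

\begin{proof}
We construct classical simple groups $T_i$, of degree $m_i\le m$ and with field parameter $q$, together with $d$-bounded subgroups $B_i\le T_i$. Begin with $T_0=T$ and $B_0=B$, and stop if $B_i=T_i$ or $m_i<m/2$. Otherwise, the order formulas give
\[
\log|T_i|\ge\tfrac13m_i^2\log q\ge\tfrac1{12}\log|T|.
\]
Choose a maximal subgroup $M$ of $T_i$ containing $B_i$, and recall that $|T_i|\le[T_i:M]^{b(T_i,M)}$.

Suppose that $M$ is not a subspace subgroup, or is the stabiliser of a subspace of dimension $k$ with $m_i/4<k\le m_i/2$. Then $b(T_i,M)\le15$ by Theorem~\ref{thm:known}(c),(d). Hence
\begin{equation}\label{eq:stop}
\log[T_i:B_i]\ge\tfrac1{180}\log|T|,
\end{equation}
and we stop.

In the remaining cases, $M$ has a classical composition factor $T_{i+1}$ with field parameter $q$ such that
\begin{equation}\label{eq:drop}
\log[T_i:M]\ge\frac{m_i-m_{i+1}}{96m}\log|T|.
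\end{equation}
Indeed, if $M=\mathrm O^\pm_{m_i}(q)<\Sp_{m_i}(q)$, we have $m_{i+1}=m_i$. If $M$ is the stabiliser of a subspace of dimension $k\le m_i/4$, then $M$ has such a factor with $m_{i+1}\ge m_i-2k\ge10$, and $b(T_i,M)\le m_i/k+11\le4m/k$.

Write $T_{i+1}=X/Y$ with $Y\trianglelefteq X\le M$, and put $B_{i+1}=(B_i\cap X)Y/Y$. Then
\begin{equation}\label{eq:chain}
[T_i:B_i]\ge[T_i:M]\,[T_{i+1}:B_{i+1}].
\end{equation}

The orders $|T_i|$ decrease, so the process stops. If it stops at \eqref{eq:stop}, the result follows from \eqref{eq:chain}. Otherwise the final degree is at most $\max\{d,m/2\}$, so it differs from $m$ by at least $(m-d)/2$. Summing \eqref{eq:drop} and using \eqref{eq:chain} completes the proof.
\end{proof}

\section{Completion of the proof}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Suppose first that $\deg T=0$, so that only (i) is at issue. Apart from finitely many groups, $T$ is of Lie type and bounded rank. So every proper subgroup of $T$ has index at least $|\Aut(T)|^\epsilon$, for an absolute constant $\epsilon>0$. Applying Theorem~\ref{thm:known}(a) to a maximal subgroup of $TB$ containing $B$ gives $b(TB,B)=O(1)$.

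Now let $m=\deg T\ge9$. We claim that
\begin{equation}\label{eq:outer}
b(TB,B)\le b(T,B\cap T)+9.
\end{equation}
Some $b(T,B\cap T)$ conjugates of $B$ intersect in a subgroup $K$ with $K\cap T=1$, so $|K|\le|\Out(T)|$. If $T$ is alternating, then $|K|\le2$ and one more conjugate suffices. If $T$ is classical with field parameter $q$, then $|K|\le q^4$. By \eqref{eq:fpr}, the probability that a nonidentity element of $K$ lies in nine independent random conjugates of $B$ is at most $q^4q^{-9/2}<1$. This proves \eqref{eq:outer}.

Proposition~\ref{prop:alt} and Lemma~\ref{lem:dim} now give $b(TB,B)\le m+33$. So (i) holds for all sufficiently large $c_1$.

Suppose that $B$ is $d$-bounded, $d\ge164$ and $m\ge d+c_1$. By \eqref{eq:outer}, Proposition~\ref{prop:alt} and Lemmas~\ref{lem:char} and~\ref{lem:index},
\[
b(TB,B)\le C\Bigl(\sqrt d\,\log d+\frac d{c_1}\Bigr),
\]
where $C$ is an absolute constant independent of $c_1$. Choose $c_1\ge4C$. Then choose $d_0\ge164$ such that $C\sqrt d\log d\le d/4$ for all $d\ge d_0$. This proves (ii).
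\end{proof}

\begin{proof}[Proof of Theorem~A]
Choose $d_1$ such that Theorem~\ref{thm:global} holds for all $d\ge d_1$, and put $d=d(H)+c_0+d_1$. By Lemma~\ref{lem:sections}, $H$ is $d$-bounded. Theorem~\ref{thm:global} then gives
\[
b(G,H)\le d(H)+c_0+d_1+2c_1+5.\qedhere
\]
\end{proof}

\section*{Declaration of AI use}

This paper was written by Claude, an AI system made by Anthropic.

\end{document}
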